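\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\bfk}{{\bf k}} \nc{\Qb}{\overline{\mathbb Q}} \nc{\ot}{\otimes}
\nc{\lc}{\lfloor} \nc{\rc}{\rfloor}
\nc{\cB}{\mathcal B} \nc{\cH}{\mathcal H} \nc{\cK}{\mathcal K} \nc{\cM}{\mathcal M}
\nc{\cN}{\mathcal N} \nc{\cO}{\mathcal O} \nc{\cR}{\mathcal R} \nc{\cS}{\mathcal S}
\nc{\cT}{\mathcal T}
\nc{\fa}{\mathfrak a} \nc{\fc}{\mathfrak c} \nc{\fm}{\mathfrak m} \nc{\fo}{\mathfrak o}
\nc{\fp}{\mathfrak p} \nc{\fq}{\mathfrak q} \nc{\fr}{\mathfrak r} \nc{\fS}{\mathfrak S}
\nc{\Mat}{\mathrm{Mat}} \nc{\Inc}{\mathrm{Inc}} \nc{\Hom}{\mathrm{Hom}} \nc{\Sym}{\mathrm{Sym}}
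\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\rad}{rad} \DeclareMathOperator{\ini}{in}

\begin{document}

\title{Averaging algebras, trace identities and the Specht problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the finite basis problem for identities of averaging operators on associative algebras in characteristic zero. We prove that every system of identities is equivalent to a finite subsystem, both for operators with central values on semiprime algebras and for operators with scalar values on arbitrary algebras. The second case solves the Specht problem for algebras with a scalar trace, or with any linear functional. Both cases follow from the ascending chain condition for radical T-ideals in the polynomial ring on all noncommutative moments. This chain condition contains the finite basis theorems of Kemer and Shchigolev and, in characteristic zero, Draisma's topological noetherianity of polynomial functors. For operators with noncentral values, finiteness fails even on prime algebras.
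\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a field $\bfk$ of characteristic zero. An averaging algebra is an associative $\bfk$-algebra $R$ carrying a linear operator $P$ with
\begin{equation}\label{eq:av}
P(a)P(b)=P(aP(b))=P(P(a)b) \quad\text{for all } a,b\in R.
\end{equation}
The rule goes back to the work of O.~Reynolds~\cite{Re} on turbulence. In the 1950s it was studied on function algebras by G.~Birkhoff~\cite{Bi}, S.-T.~C. Moy~\cite{Mo} and J.~L. Kelley~\cite{Kel}, with conditional expectation as the leading example. A state on an operator algebra and a trace on a noncommutative algebra also satisfy Eq.~(\ref{eq:av}). In all these examples the values of $P$ are central.

G.-C. Rota~\cite{Ro} asked for all the algebraic identities that a linear operator on an algebra can satisfy. For averaging operators, the possible identities are the elements of the free averaging algebra. It was constructed by W.~Cao~\cite{Cao} in the commutative case and by J.~Pei and L.~Guo~\cite{PG} in general. With the free object in hand, a basic question about its identities is that of W.~Specht~\cite{Sp}: is every system of identities equivalent to a finite one?

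For associative algebras with no operator, A.~R. Kemer~\cite{Ke} answered this question positively. V.~V. Shchigolev~\cite{Sh} extended the answer to T-spaces, and there are versions for gradings~\cite{AK} and involutions~\cite{Sv}; see~\cite{Dre} for a survey. An averaging operator brings a new difficulty, since its values can be multiplied together and so the identities are nonlinear in $P$. For the usual trace on matrices, a basis of identities was found by Yu.~P. Razmyslov~\cite{Ra2} and C.~Procesi~\cite{Pr}. Arbitrary scalar traces have been studied on particular algebras, such as diagonal matrices, where the problem already involves the equations of secant varieties~\cite{IKL,AIMP}.

A nonlinear finiteness theorem of a different origin is due to J.~Draisma~\cite{Dr}. It says that a closed condition on finitely many tensors of fixed orders, if it is stable under linear substitutions, is given by finitely many equations up to such substitutions. A linear functional $\varphi$ on an algebra, however, produces tensors $\varphi(a_1\cdots a_n)$ of all orders at once.

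In this paper we prove a common generalization of these finiteness theorems.

\smallskip
\noindent{\bf Main Theorem} (Theorems~\ref{thm:main} and~\ref{thm:ave}). {\it The polynomial ring on the noncommutative moments of finitely many linear functionals satisfies the ascending chain condition on radical ideals stable under substitutions. Consequently, every system of identities is equivalent to a finite subsystem for averaging operators with central values on semiprime algebras, and for averaging operators with scalar values on arbitrary algebras.}
\smallskip

No condition is placed on the number of variables or on the growth of the algebras, and the operator need not be a trace. The restriction to radical ideals remains. Removing it would prove that finitely generated $\mathrm{GL}$-algebras are noetherian, which is recorded as a leading open question in~\cite{CDS}.

In Section~\ref{sec:basis} we state the chain condition, derive its consequences and show that centrality cannot be dropped. Section~\ref{sec:ord} treats tensor powers of relatively free algebras. There we combine the ordered Gr\"obner method of Sam and Snowden~\cite{SS} with Razmyslov's central polynomials and Kemer's passage to superalgebras. The commutative counterpart is found in~\cite{SS,FKK}, and a similar pairing of Higman's lemma with invariant theory in~\cite{Kh}. In Section~\ref{sec:adm} we give up most of the linear substitutions and prove a generic freeness theorem, using an idea of Artin, Small and Zhang~\cite{ASZ}. In Section~\ref{sec:proof} we apply it to the leading differentials of a prime ideal. This last step follows the pattern of the Ritt--Raudenbush theorem~\cite{Ka}, which was adapted to Poisson ideals in~\cite{LS}. We do not use the finiteness theorems of Kemer, Shchigolev or Draisma.

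\section{Identities and basis theorems for averaging algebras}\label{sec:basis}
{\bf Convention.} Algebras are associative and need not have a unit, and $A^+$ is $A$ with a unit adjoined. We write ACC for the ascending chain condition.

\subsection{Definitions and the chain condition}
Let $F_\bfk$ be the free nonunitary $\bfk$-algebra on $X=\{x_1,x_2,\dots\}$. For $m\geq1$, define the {\bf moment ring}
$$\cS_m:=\bfk[\,y_i(w)\mid 1\le i\le m,\ w \text{ a possibly empty word in } X\,],$$
a commutative polynomial ring, and extend each $y_i$ linearly to $F_\bfk^+$. An endomorphism $\theta$ of $F_\bfk$ acts on $\cS_m$ by $y_i(w)\mapsto y_i(\theta w)$, where $\theta 1=1$.

\begin{defn}
A {\bf T-ideal} of $\cS_m$ is an ideal stable under all endomorphisms of $F_\bfk$.
\end{defn}

\begin{theorem}\label{thm:main}
The radical T-ideals of $\cS_m$ satisfy ACC.
\end{theorem}

The proof occupies Sections~\ref{sec:ord}--\ref{sec:proof}. We first give the consequences.

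Let $A$ be a $\bfk$-algebra, $K\supseteq\bfk$ a field and $\varphi_1,\dots,\varphi_m:A^+\to K$ linear maps. We call $s\in\cS_m$ an {\bf identity} of $(A,\varphi_1,\dots,\varphi_m)$ if it vanishes under $y_i(w)\mapsto\varphi_i(w(a))$ for every sequence $a$ in $A$. The identities form a radical T-ideal. By Theorem~\ref{thm:main}, the radical T-ideal generated by a set is generated by a finite subset of it. Thus we obtain

\begin{coro}\label{co:fun}
Every $\Sigma\subseteq\cS_m$ has a finite subset $\Sigma_0$ such that each $(A,\varphi_1,\dots,\varphi_m)$ satisfying $\Sigma_0$ satisfies $\Sigma$.
\end{coro}

\begin{remark}
Let $U\subseteq F_\bfk$ be a subspace stable under endomorphisms. Then $y_1(U)$ generates a prime T-ideal, which determines $U$. So the linear case of Theorem~\ref{thm:main} gives the theorems of Kemer and Shchigolev.

Next let $V=\bfk X$, and let $\fa$ be an ideal of $\Sym(V^{\ot d_1}\oplus\dots\oplus V^{\ot d_m})$ stable under linear substitutions. Identify the $i$-th summand with the span of the $y_i(w)$ with $|w|=d_i$. Then $\fa$ and the $y_i(w)$ with $|w|>d_i$ generate a T-ideal of $\cS_m$. It determines $\fa$, and it is radical if $\fa$ is. This gives Draisma's theorem in characteristic zero. It also shows that ACC for all T-ideals would settle the question in~\cite{CDS}.
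\end{remark}

\subsection{The basis theorem for averaging algebras}
As in~\cite{PG}, {\bf bracketed words} are built from $X$ by concatenation and by the operation $w\mapsto\lc w\rc$, which is evaluated as $P$. An identity for averaging algebras is a linear combination of bracketed words.

\begin{theorem}\label{thm:ave}
Every set $\Sigma$ of identities for averaging algebras has a finite subset $\Sigma_0$ which implies $\Sigma$ in all averaging algebras $(R,P)$ of the following two kinds.
\begin{enumerate}
\item\label{it:sp} $R$ is semiprime and $P(R)$ is central.
\item\label{it:sc} $R$ is a unitary algebra over a field $K\supseteq\bfk$ and $P:R\to K1$ is $K$-linear.
\end{enumerate}
\end{theorem}

\begin{proof}
By a {\bf chart} we mean a homomorphism $\pi$ from $R$ to a unitary algebra $\bar R$ over a field $K\supseteq\bfk$, together with $\lambda\in K$, such that $\pi P(R)\subseteq K$ and $\pi P^2=\lambda\,\pi P$. We first show that the charts separate the elements of $R$.

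In case~(\ref{it:sc}), take $\pi=\mathrm{id}$ and $\lambda=P(1)$. In case~(\ref{it:sp}), it suffices to find a chart whose kernel is a given prime ideal $\fp$. If $P(R)\subseteq\fp$, take $\bar R=(R/\fp)^+$ and $\lambda=0$. Otherwise the image of $P(R)$ in $R/\fp$ is a central subalgebra whose nonzero elements are not zero divisors. Invert them to obtain $\bar R$ and $K$. Eq.~(\ref{eq:av}) gives $P^2(a)P(b)=P(a)P^2(b)$, so $\lambda$ exists.

Now equip $F_\bfk^+\ot\cS_1$ with the operator $w\ot s\mapsto 1\ot y_1(w)s$. For an identity $f$, write its value at the elements $x_i\ot 1$ as $\sum_w w\ot s_w$, and put $\hat f:=\sum_w y_2(w)s_w\in\cS_2$.

Given a chart, define $\varphi_1:R^+\to K$ by $\varphi_1|_R=\pi P$ and $\varphi_1(1)=\lambda$. Suppose a bracketed word has the value $w\ot s$ in $F_\bfk^+\ot\cS_1$. Then its value at a sequence $a$ in $R$ has the form $w(a)c$, where $c\in P(R)\cup\{1\}$ and $\pi(c)$ is the value of $s$. Indeed, this property is preserved by products because $P(R)$ is a central subalgebra. It is preserved by brackets because $P(w(a)c)=P(w(a))c$ when $w\ne1$, and $\pi P(c)=\lambda\pi(c)$ when $w=1$.

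Let $\psi:\bar R\to K$ be $K$-linear and put $\varphi_2=\psi\pi$ on $R^+$. Then $\hat f$ takes the value $\psi\pi(f(a))$. Hence $f$ holds in $(R,P)$ if and only if $\hat f$ holds in all the triples $(R,\varphi_1,\varphi_2)$ so obtained. Now apply Corollary~\ref{co:fun}.
\end{proof}

\subsection{Operators with noncentral values}
Define bracketed words in one variable by
$$b_0=\lc x\lc x\rc x\lc x\rc x\rc,\qquad b_{n+1}=\lc xb_nx\rc,\qquad w_n=\lc x\lc x\rc xb_nx\rc .$$

\begin{prop}
For each $n\geq0$ there is an averaging operator on a prime algebra which satisfies $w_m=0$ for all $m\ne n$, but not $w_n=0$.
\end{prop}

\begin{proof}
The bracket pairs of a word form a rooted forest under nesting. The tree $\tau_m$ of $w_m$ has exactly two vertices with two children, and their distance is $m+1$. So an injection $\tau_m\to\tau_n$ preserving the parent relation exists only for $m=n$.

Consider the bracketed words on $\{x\}$ which have two adjacent bracket symbols, or whose forest admits such an injection from some $\tau_m$ with $m\neq n$. They span an ideal stable under $\lc\ \rc$. Let $(A,P)$ be the quotient. All three terms of Eq.~(\ref{eq:av}) vanish in $A$, and so does every value of $w_m$ for $m\ne n$, while $w_n\ne0$.

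Let $R$ be the free product of the nonunitary algebras $A$ and $z\bfk[z]$, and let $\varepsilon:R\to A$ be the retraction killing $z$. Then $R$ is prime, since $uzv\ne0$ for $u,v\ne0$. The operator $P\varepsilon$ has the required properties.
\end{proof}

\section{Ordered products and tensor powers of PI-algebras}\label{sec:ord}
{\bf Convention.} In this section and the next, the ground field is $\Qb$. We put $F=F_{\Qb}$ and $V=\Qb X$, and $\Lambda$ is a commutative noetherian $\Qb$-algebra.

\subsection{T-modules and ordered products}
A {\bf T-module} over $\Lambda$ is a right module over the operad of nonunitary associative algebras. It consists of $\Lambda$-modules $M(T)$, functorial in bijections of finite sets $T$ of variables, with associative operations that replace a variable by a multilinear word. We identify $M$ with $\bigoplus_n M(n)\ot_{\fS_n}V^{\ot n}$. This module is graded by multidegree, the $M(T)$ are its multilinear parts, and the endomorphisms and derivations of $F$ act on it. By linearization, T-submodules are the submodules stable under endomorphisms. The basic examples are $F^{\ot p}$, $p\ge0$, with the diagonal action. For $\Xi\subseteq X$, let $M[\Xi]$ be the part of $M$ involving only variables in $\Xi$.

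Let $I_p(d,\ell)\subseteq F^{\ot p}$ be the intersection of the kernels of $\rho^{\ot p}$, where $\rho:F\to B$ runs over the homomorphisms to finite dimensional algebras with $\dim B/\rad B\le d$ and $(\rad B)^\ell=0$. A T-module over $\Qb$ has {\bf level} $\le d$ if it is a subquotient of a finite direct sum of modules $F^{\ot p}/I_p(d,\ell)$.

Let $M_1,\dots,M_s$ be T-modules over $\Qb$. A {\bf colored set} is a finite linearly ordered set $T$ of variables, each having a color in $\{1,\dots,s\}$ and a parity. Isomorphic colored sets are identified, and $T_i$ denotes the part of color $i$. We call a set of variables {\bf even} if it has an even number of odd elements. The {\bf ordered product} $\cM=M_1\boxtimes\dots\boxtimes M_s$ is the family
$$\cM(T):=\Lambda\ot M_1(T_1)\ot\dots\ot M_s(T_s).$$
A {\bf move at} $x\in T$ is a map $\cM(T)\to\cM(T\sqcup U)$ given by a substitution $x\mapsto ux$. Here $U$ is a nonempty even set of new variables, all larger than $x$ and of the color of $x$, and $u$ is a multilinear word in $U$. A {\bf submodule} $\cN$ is a family of $\Lambda$-submodules closed under moves. An element $h\in\cM(T)$ is {\bf $j$-inert modulo $\cN$} if $|T|\ge j$ and every move at one of the $j$ smallest variables sends $h$ into $\cN$.

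\begin{defn}
An ordered product, or a subquotient of a finite sum of them, is {\bf tame} if its submodules satisfy ACC and, for every submodule $\cN$, there is a $j$ such that all elements $j$-inert modulo $\cN$ lie in $\cN$.
\end{defn}

Tameness passes to submodules and quotients. It also passes to extensions. To see the second condition when $\cM'$ and $\cM/\cM'$ are tame, note that for large $j$ a $j$-inert element lies in $\cN+\cM'$, and its summand in $\cM'$ is $j$-inert modulo $\cN\cap\cM'$.

\begin{theorem}\label{thm:tame}
An ordered product of T-modules of finite level is tame.
\end{theorem}

We prepare the proof in the next subsection.

\subsection{Matrix covariants}
Let $W$ be a finite dimensional rational $\mathrm{PGL}_n$-module. Let $C=C_{n,W}$ be the T-module of equivariant polynomial maps $\Mat_n^X\to W$, and let $\cT=\cT_n$ be the ring of invariants. Thus $C(T)=\Hom_{\mathrm{PGL}_n}(\Mat_n^{\ot T},W)$, and the partitions occurring in $C$ have at most $n^2$ rows. Let $\fc=\fc_n$ consist of those $c\in\cT$ such that, for every $t\in\cT$, the scalar matrix $ct$ is given by an element of $F$. This is an ideal and a T-submodule of $\cT$.

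\begin{lemma}\label{lem:level}
$C$ has level $\le n^2$, and $C/\fc^eC$ has level $\le n^2-1$ for every $e\geq 1$.
\end{lemma}

\begin{proof}
Every irreducible $\mathrm{PGL}_n$-module is a summand of some $\Mat_n^{\ot q}$, so we may assume $W=\Mat_n^{\ot q}$. By the first fundamental theorem of matrix invariants~\cite{Pr}, $C$ is spanned by the maps
$$\tr(w_1)\cdots\tr(w_b)\,(w'_1\ot\dots\ot w'_q)\,\sigma,\qquad \sigma\in\fS_q,$$
where the $w_i$ are nonempty words and the $w_i'$ are words. The fundamental trace identity~\cite{Pr,Ra2} rewrites a product of $n+1$ traces with fewer traces, so we may take $b\le n$. Hence $C$ is the sum of the images of finitely many maps $F^{\ot p}\to C$, each being evaluation in $\Mat_n^{\ot p}$ followed by a linear map. This proves the first claim.

Razmyslov~\cite{Ra1} constructed a multilinear polynomial $g$ which is central and not identically zero on $\Mat_n$, and which alternates in $x_1,\dots,x_{n^2}$; see also~\cite{AGPR}. Alternation gives
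$$n\tr(z)\,g=\sum_{i\le n^2} g|_{x_i\mapsto zx_i}.$$
So all values of $g$ at words belong to $\fc$. Take a set $\Xi$ of $n^2$ variables, let $\cO$ be the coordinate ring of $\Mat_n^\Xi$, and put $J=\fc[\Xi]\cO$. It follows that a zero of $J$ cannot generate the algebra $\Mat_n$. By the Nullstellensatz with nilpotents~\cite{EH}, there is an $e'$ such that $J^e$ contains $\bigcap_{\fm\supseteq J}\fm^{e'}$, where $\fm$ runs over maximal ideals.

For such an $\fm$, let $B$ be the subalgebra of $\Mat_n(\cO/\fm^{e'})$ generated by the generic matrices. Its reduction modulo $\fm$ is a proper subalgebra of $\Mat_n$. So $\dim B/\rad B<n^2$ and $(\rad B)^{ne'}=0$. Therefore each of our maps sends $I_p(n^2-1,ne')[\Xi]$ into
$$(J^e\ot W)^{\mathrm{PGL}_n}=\fc[\Xi]^e\,C[\Xi],$$
the equality being due to the Reynolds operator. Since only partitions with at most $n^2$ rows occur, an inclusion of T-submodules of $C$ can be tested in the variables $\Xi$. Thus $I_p(n^2-1,ne')$ is sent into $\fc^eC$.
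\end{proof}

Call a T-module {\bf passive} if it is a finite direct sum of modules $\Sym^q(F/F^2)$, $q\geq0$. Such a module has level $0$, and moves act on it by zero. An ordered product $\cM$ is {\bf standard} if each factor is either passive or of the form $C_a=C_{n_a,W_a}$. The colors $a$ of the second kind are {\bf active}, and we write $\cT_a$ and $\fc_a$ for the corresponding rings and ideals. Let $\cM^{(e)}\subseteq\cM$ be obtained by replacing every $C_a$ by $\fc_a^eC_a$.

A {\bf multiple} of $h\in\cM(T)$ is an element $h\prod_a t_a$ with $t_a\in\cT_a(U_a)$. Here, for each active $a$, the set $U_a$ is an even set of new variables of color $a$, all larger than $\min T_a$, and it is empty if $T_a$ is. For a set $\cN$ of elements of $\cM$, let $\cT\cN$ be the $\Lambda$-span of their multiples. Let $\fc\cN$ be the span of those multiples in which $t_a\in\fc_a$ for every $a$.

\begin{lemma}\label{lem:AR}
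For every set $\cN$ of elements of a standard product $\cM$, there are a finite subset $\cN_0\subseteq\cN$ and an $e\geq1$ such that $\cN\cap\cM^{(e)}\subseteq\fc\cN_0$.
\end{lemma}

\begin{proof}
We imitate the proof of the Artin--Rees lemma. Form $\cH$ from $\cM$ by replacing each $C_a$ by the Rees module $\bigoplus_e\fc_a^eC_a$. Define multiples in $\cH$ by taking $t_a$ in the Rees ring $\bigoplus_e\fc_a^e$. We claim that the families of $\Lambda$-submodules of $\cH$ closed under multiples satisfy ACC.

Grant this, and intersect each summand of $\cH$ with $\cT\cN$. The resulting family is generated by finitely many elements that are homogeneous for the Rees gradings. They lie in $\cT\cN_0$ for a finite set $\cN_0\subseteq\cN$, and any $e$ exceeding all their Rees degrees will do.

To prove the claim, choose $n_a^2$ variables for each active color $a$ and each parity $\epsilon$, and let $E_{a,\epsilon}$ be their span. Put $H=\prod\mathrm{GL}(E_{a,\epsilon})$. Restrict the Rees rings and modules to these variables, and take the tensor products over all $a$ and with $\Lambda$. By Hilbert's finiteness theorem we obtain a noetherian ring $\cR_*$ and a finitely generated $\cR_*$-module $\cH_*$. Since the partitions of color $a$ have at most $n_a^2$ rows, Schur--Weyl duality gives
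$$\cH(T)=\widetilde\cH(T)^H,\qquad \widetilde\cH(T):=Z(T)\ot\bigotimes_{x\in T\text{ active}}E_x^*\ot\cH_* .$$
Here $Z(T)$ is the product of the passive factors, and $E_x$ is the space for the color and parity of $x$. Under this identification, taking a multiple is multiplication by an $H$-invariant element of $\bigotimes_{x\in U}E_x^*\ot\cR_*$, where $U=\bigsqcup U_a$. Let all elements of these spaces act on $\widetilde\cH$. By the Reynolds operator, a closed family in $\cH$ is the invariant part of the closed family it generates in $\widetilde\cH$. So it suffices to prove ACC in $\widetilde\cH$.

Splitting the passive factors, we may assume $\dim Z(T)\leq 1$. After choosing bases of the $E_{a,\epsilon}^*$, we see that $\widetilde\cH$ is a sum of copies of $\cH_*$ indexed by words in a finite alphabet. Write $v\preceq v'$ if $v'$ arises from $v$ by inserting letters in the manner allowed above.

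This is a well-quasi-order. Indeed, mark the passive letters and the first letter of each active color. The number of marks is bounded. In an infinite sequence of words we may therefore fix this number, and also the parity of the number of odd letters of each color. Higman's lemma~\cite{Hi} then makes one marked word a subsequence of a later one, and the corresponding insertion is allowed.

Order the words over each $T$ lexicographically. This order is preserved by insertions. For a closed family $\cK$, the module $L_v(\cK)\subseteq\cH_*$ of leading coefficients at $v$ thus increases with $v$ under $\preceq$. Given a strict chain $\cK_1\subsetneq\cK_2\subsetneq\cdots$, choose $v_i$ with $L_{v_i}(\cK_i)\ne L_{v_i}(\cK_{i+1})$. Along an infinite $\preceq$-increasing subsequence of the $v_i$, the modules $L_{v_i}(\cK_i)$ increase strictly. This is impossible, since $\cH_*$ is noetherian.
\end{proof}

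\subsection{The proof of Theorem~\ref{thm:tame}}
We use induction on the sum $D$ of the levels of the factors.

\smallskip\noindent
{\bf Step 1. A standard product $\cM$ with $\sum n_a^2\le D$ is tame.} If there is no active color, then $\bigoplus_T\cM(T)$ is a finitely generated $\Lambda$-module and the claim is clear. Otherwise $\cM/\cM^{(e)}$ embeds in the sum over $a$ of the products in which $C_a$ is replaced by $C_a/\fc_a^eC_a$. So it is tame by Lemma~\ref{lem:level} and the induction hypothesis.

An element of $\fc_a(U_a)$ is given by a multilinear central polynomial. Hence multiplication by it is a linear combination of moves at $\min T_a$. In particular, $\fc\cN\subseteq\cN$ for every submodule $\cN$.

Apply Lemma~\ref{lem:AR} to the union $\cN$ of an ascending chain of submodules. Some member of the chain contains $\cN_0$, and so it contains $\cN\cap\cM^{(e)}$. The images of the chain in $\cM/\cM^{(e)}$ also stabilize. This proves ACC.

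Now fix a submodule $\cN$. Let $\cN^*$ be the set of those $h\in\cM(T)$, for all $T$, for which there is an active $a$ such that $T_a\neq\emptyset$ and all moves at $\min T_a$ send $h$ into $\cN$. Multiplying in the color $a$ first, we see that $\fc\cN^*\subseteq\cN$. So $\cN^*\cap\cM^{(e)}\subseteq\cN$ for some $e$.

Take $j$ larger than the possible number of passive variables, and large enough for the image of $\cN$ in $\cM/\cM^{(e)}$. An element that is $j$-inert modulo $\cN$ is then congruent modulo $\cN$ to a $j$-inert element of $\cM^{(e)}$. The latter lies in $\cN^*$, and hence in $\cN$.

\smallskip\noindent
{\bf Step 2. Splitting a factor into matrix blocks.} The ordered product is exact in each factor, so we may assume that each factor has the form $F^{\ot p}/I_p(d,\ell)$. This module embeds in a finite sum of modules $M_S$. Here $S$ is a semisimple algebra of dimension $\le d$, and $M_S$ is defined like $F^{\ot p}/I_p(d,\ell)$, using only the algebras $B$ with $B/\rad B\cong S$. So we may assume that each factor is some $M_S$. Consider $M_S\boxtimes\cM'$, where $S=S_1\times\dots\times S_r$ and $S_a=\Mat_{n_a}$.

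Let $\hat S$ be the free product of $S$ and $F$, modulo the $\ell$-th power of the ideal generated by $X$. The group $G=\prod\mathrm{PGL}_{n_a}$ acts on $\hat S$, fixing $X$. Let $E(Y)$ be the part of $\hat S^{\ot p}$ that is multilinear in a set $Y$ of variables. It is finite dimensional, and it is zero for $|Y|>p\ell$.

A {\bf pattern} is a map $\pi:T\to\{0,\dots,r\}$. For $h\in F^{\ot p}(T)$, substitute an element of $S_{\pi(x)}$ for $x$ when $\pi(x)\ne0$, and keep the other variables. This defines an equivariant multilinear map
$$\Phi_\pi(h):\prod_{\pi(x)\ne0}S_{\pi(x)}\longrightarrow E(\pi^{-1}(0)).$$
By the Wedderburn decomposition $B=S\oplus\rad B$, the element $h$ vanishes in $M_S$ exactly when all $\Phi_\pi(h)$ vanish.

Choose $\mathrm{PGL}_{n_a}$-modules $W_a$, a passive module $Z$, and $G$-embeddings $E(Y)\to Z(Y)\ot W_1\ot\dots\ot W_r$, one for each size of the ordered set $Y$. Put
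$$\cM^\flat:=Z\boxtimes C_{n_1,W_1}\boxtimes\dots\boxtimes C_{n_r,W_r}\boxtimes\cM'.$$
Applying $\Phi_\pi$ in the first factor gives jointly injective maps $(M_S\boxtimes\cM')(T)\to\cM^\flat(T,\pi)$, where $(T,\pi)$ is $T$ with its first color class recolored by $\pi$. We show next that $M_S\boxtimes\cM'$ is tame if $\cM^\flat$ is. Since $\sum n_a^2\le d$, doing this for every factor reduces the theorem to Step~1.

\smallskip\noindent
{\bf Step 3. Leading patterns.} Put $\pi>\pi'$ if $\pi$ has fewer zeros, or if they have equally many zeros and $\pi$ has the smaller value at the first place where they differ. For a submodule $\cN$ of $M_S\boxtimes\cM'$, define
$$(\ini\cN)(T,\pi):=\{\Phi_\pi(h)\mid h\in\cN(T),\ \Phi_{\pi'}(h)=0\text{ for all }\pi'>\pi\}.$$
Moves in the colors of $\cM'$ commute with all $\Phi_\pi$, and moves in the color of $Z$ are zero. For the remaining moves we may ignore the variables of $\cM'$.

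Let $\Phi_{\pi'}(h)=0$ for all $\pi'>\pi$. Let $\mu$ be a move $x\mapsto ux$ with new variables $U$, where $\pi(x)\ne0$. Extend $\pi$ to $\pi^+$ by the value $\pi(x)$ on $U$. We claim that
\begin{equation}\label{eq:lead}
\Phi_{\pi^+}(\mu h)=\mu\,\Phi_\pi(h),\qquad \Phi_\kappa(\mu h)=0\ \text{ for all }\kappa>\pi^+.
\end{equation}
The first equation is immediate. For the second, suppose $\Phi_\kappa(\mu h)\ne0$.

{\bf Case 1. Suppose $\kappa$ has no zero on $U\cup\{x\}$.} Different blocks of $S$ annihilate each other, so $\kappa$ is constant on this set. Also $\Phi_{\kappa|_T}(h)\ne0$, so $\kappa|_T\le\pi$. As $U$ lies after $x$, we get $\kappa\le\pi^+$.

{\bf Case 2. Suppose $\kappa$ has a zero on $U\cup\{x\}$.} Let $\kappa'$ be $\kappa|_T$ with its value at $x$ replaced by $0$. The value of $ux$ lies in the ideal generated by $X$. So each value of $\Phi_\kappa(\mu h)$ is the image of a value of $\Phi_{\kappa'}(h)$ under an endomorphism of $\hat S$, and hence $\kappa'\le\pi$. If $\kappa$ has more zeros than $\pi$, then $\kappa<\pi^+$. Otherwise $\kappa$, $\kappa'$ and $\pi$ have equally many zeros. Since $\kappa'\le\pi$ and $\kappa'(x)=0\ne\pi(x)$, the patterns $\kappa'$ and $\pi$ first differ before $x$. So again $\kappa<\pi^+$.

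This proves Eq.~(\ref{eq:lead}), and so $\ini\cN$ is a submodule of $\cM^\flat$. Nested submodules with the same initial submodule are equal, which gives ACC.

Finally, let $h\notin\cN$ be $j$-inert modulo $\cN$. Change $h$ by an element of $\cN$ so that the largest $\pi$ with $\Phi_\pi(h)\ne0$ is as small as possible. Then $\Phi_\pi(h)\notin\ini\cN$, and by Eq.~(\ref{eq:lead}) it is $j$-inert modulo $\ini\cN$. Hence $j$ is bounded. This completes the proof of Theorem~\ref{thm:tame}.

\subsection{Tensor powers of relatively free algebras}
A {\bf PI-module} is a subquotient of the T-module $\Lambda\ot(F/I)^{\ot p}$ for a nonzero T-ideal $I$ of $F$. To {\bf double} a variable $x$ in a multilinear element is to replace it by a product of two new variables. We call $x$ {\bf dead} in that element if the result is zero.

\begin{prop}\label{pp:pi}
The T-submodules of a PI-module satisfy ACC. The number of dead variables in its nonzero multilinear elements is bounded.
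\end{prop}

\begin{proof}
It suffices to treat the quotients of $M=\Lambda\ot(F/I)^{\ot p}$. We regard T-submodules of $M$ as T-submodules $N$ of $\Lambda\ot F^{\ot p}$.

By the hook theorem~\cite{AR}, the partitions occurring in $F/I$ lie in a fixed hook. By the Littlewood--Richardson rule, the same holds for $M$. So, for a superspace $E$ of sufficiently large finite dimension $r|r$, the exact functor
$$Q\mapsto Q\langle E\rangle:=\bigoplus_nQ(n)\ot_{\fS_n}E^{\ot n}$$
kills no nonzero $\fS_n$-subquotient of any $M(n)$~\cite{BR}.

The algebra $F\langle E\rangle$ is free on a basis of $E$, and $F^{\ot p}\langle E\rangle=F\langle E\rangle^{\ot p}$. Let $T$ be ordered and have parities. For $h$ multilinear in $T$, let $h^*$ be obtained by multiplying each monomial by the sign of the order in which its odd variables appear. Then $N\langle E\rangle$ is spanned by the values of the $h^*$, $h\in N(T)$, at vectors of $E$ of the prescribed parities. Substitution of a word for a variable of the same parity commutes with $*$ up to sign. Hence $N\langle E\rangle$ also contains the values of these $h^*$ at elements of $F\langle E\rangle$ of the prescribed parities.

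In particular, $A=F\langle E\rangle/I\langle E\rangle$ is a finitely generated superalgebra whose even part satisfies $I$. An algebra graded by a finite group is PI when its neutral component is~\cite{BC}, so $A$ is PI. A finitely generated PI-algebra satisfies all identities of some $\Mat_n$. This is a standard consequence of the Razmyslov--Kemer--Braun nilpotence theorem and Lewin's theorem; see~\cite{AGPR,Le}. Taking $B=\Mat_n\times\dots\times\Mat_n$, we see that $I_p(pn^2,1)$ vanishes in the $p$-th tensor power of the algebra of generic $n\times n$ matrices. So all its values in $A^{\ot p}$ vanish.

Let $\widetilde N(T)$ consist of the elements of $\Lambda\ot F^{\ot p}(T)$ all of whose values at elements of $F\langle E\rangle$ of the prescribed parities lie in $N\langle E\rangle$. By the above, $\widetilde N$ defines a submodule of the ordered product with the single factor $F^{\ot p}/I_p(pn^2,1)$. It contains $h^*$ for $h\in N(T)$, and its values span $N\langle E\rangle$. So $N\mapsto\widetilde N$ preserves strict inclusions, and Theorem~\ref{thm:tame} gives ACC.

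Suppose $h\notin N$ is multilinear and has $j$ dead variables modulo $N$. By the choice of $E$, there are parities for which $h^*\notin\widetilde N$. Order the variables with the dead ones first. Then $h^*$ is $j$-inert modulo $\widetilde N$, so $j$ is bounded.
\end{proof}

\section{Admissible submodules and generic freeness}\label{sec:adm}
The spaces that arise from nonlinear identities will not be stable under permutations of the variables. In this section we show that less symmetry suffices.

\subsection{Admissible submodules}
Order multidegrees first by total degree, and then by the exponent of the last variable at which they differ. This is a well-order, and it is invariant under translation. Let $\Inc$ be the monoid of strictly increasing maps $X\to X$. It preserves this order.

\begin{defn}
A $\Lambda$-submodule of a T-module is {\bf admissible} if it is multigraded, stable under $\Inc$, and stable under the derivations $w\,\partial/\partial x_i$ for all words $w$ of length at least $2$.
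\end{defn}

For a multihomogeneous element $h$, let $Z(h)$ be the span of all $h(w_1,w_2,\dots)$ with $w_i\in F^2$. It is a T-submodule, and it does not change when the variables of $h$ are renamed. It contains the element obtained from the complete linearization of $h$ by doubling all variables.

\begin{lemma}\label{lem:Z}
An admissible submodule $N$ containing $h$ contains $Z(h)$.
\end{lemma}

\begin{proof}
For $t\in\Qb$, let $\theta_t$ send each variable $x_i$ of $h$ to $x_i+tw_i$ and fix the other variables. Modulo any power of $F$, it is unipotent, and so it is the exponential of a derivation with values in $F^2$. As $N$ is graded, $\theta_th\in N$. The coefficient of $t^{\deg h}$ in $\theta_t h$ is $h(w_1,w_2,\dots)$.
\end{proof}

\begin{prop}\label{pp:adm}
The admissible submodules of a PI-module $M$ satisfy ACC.
\end{prop}

\begin{proof}
The property is preserved by extensions. Suppose that $M$ fails it. By Proposition~\ref{pp:pi}, we may assume that all proper quotients of $M$ have it. Then every nonzero T-submodule of $M$ fails it, and any two nonzero T-submodules meet.

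\smallskip\noindent
{\bf Step 1. Separating the dead variables.} Let $j$ be the largest number of dead variables in a nonzero multilinear element. Fix a set $D$ of $j$ extra variables, and let $M'(Y)$ consist of the elements of $M(D\sqcup Y)$ in which all of $D$ is dead. This is a T-module with a commuting action of $\fS_j$. By the maximality of $j$, doubling a variable of $Y$ is injective on $M'(Y)$.

Regard $V$ as the T-module $F/F^2$. The natural map of T-modules $V^{\ot j}\ot_{\fS_j}M'\to M$ is injective. Indeed, the multilinear part of its source in $T$ is a direct sum over the $j$-element subsets of $T$. Doubling all variables outside one subset is injective on the image of its summand and kills the images of the others.

Decomposing $M'$ under $\fS_j$, we find a nonzero T-submodule $S\ot M''$ of $M$, where $S$ is a Schur functor of $V$ of degree $j$ and $M''$ is a summand of $M'$. It has three properties:
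\begin{enumerate}
\item $Z(h)\ne0$ for every nonzero multihomogeneous $h\in M''$;
\item any two nonzero T-submodules of $M''$ meet;
\item $S\ot(M''/Z)$ satisfies ACC on admissible submodules for every T-submodule $Z\ne0$.
\end{enumerate}
We obtain a contradiction by proving ACC for $S\ot M''$.

\smallskip\noindent
{\bf Step 2. Leading terms in $S$.} Choose ordered bases for the finitely many weight spaces of $S$ whose support is an initial segment of $X$, and transport them by $\Inc$. Order the resulting basis of $S$ by multidegree, and then by position in the chosen bases. The monoid $\Inc$ acts on this basis and preserves the order. By Dickson's lemma, applied to the gaps in the supports, the relation $b'\in\Inc\cdot b$ is a well-quasi-order.

For an admissible $N\subseteq S\ot M''$, let $N_b$ consist of those $h\in M''$ for which $N$ contains $b\ot h$ plus terms with smaller basis vectors. The derivations in question act only on $M''$, and so they preserve $N_b$. Also $\sigma N_b\subseteq N_{\sigma b}$ for $\sigma\in\Inc$. Thus $\ini N:=\bigoplus_b b\ot N_b$ is admissible, and $N\mapsto\ini N$ preserves strict inclusions.

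Let $N^1\subseteq N^2\subseteq\cdots$ be a chain, and let $\Omega$ be the set of $b$ such that some $N^i_b\ne0$. There are $b_1,\dots,b_s\in\Omega$ with $\Omega=\bigcup_q\Inc\cdot b_q$. Choose $i_0$ and nonzero multihomogeneous elements $h_q\in N^{i_0}_{b_q}$. Then $Z:=\bigcap_qZ(h_q)$ is nonzero. The proof of Lemma~\ref{lem:Z} uses only the derivations, so $N^i_{\sigma b_q}\supseteq Z(\sigma h_q)\supseteq Z$ for $i\ge i_0$. Hence
$$\Qb\Omega\ot Z\subseteq\ini N^i\subseteq\Qb\Omega\ot M''\qquad (i\ge i_0).$$
So $\ini N^i$ is determined by its image in $S\ot(M''/Z)$, and the chain stabilizes.
\end{proof}

\subsection{Generic freeness}
We now pass from PI-modules to the free algebra itself.

\begin{lemma}\label{lem:sand}
Let $K\supseteq\Qb$ be a field and let $N\ne0$ be an admissible subspace of $K\ot F$. There are T-submodules $B\subseteq B'$ of $F$ such that $K\ot B\subseteq N\subseteq K\ot B'$, the quotient $B'/B$ is a PI-module, and $B$ is finitely generated as an admissible subspace.
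\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Z}, $N$ contains a nonzero T-submodule $Z$. It is stable under inner derivations, so it is a Lie ideal. By Herstein's lemma~\cite{He}, the ideal $I$ generated by $[Z,Z]$ satisfies $[I,F]\subseteq Z$. Now $I$ is a nonzero T-ideal, and every nonzero T-ideal contains a power of a standard polynomial~\cite{Am}. So $I$ contains a nonzero T-ideal $I_1$ of $F$ generated by one multilinear polynomial.

If $N\subseteq K\ot[F,F]$, take $B=[I_1,F]$ and $B'=[F,F]$. Then $B'/B$ is a quotient of $(F/I_1)^{\ot2}$.

Otherwise choose a multihomogeneous $h\in N$ outside $K\ot[F,F]$. Linearization and doubling are injective on the span of the cyclic words. So $Z(h)$ contains a multilinear element $\sum a_ixb_i$ of degree at least $2$ with $f:=\sum b_ia_i\ne0$. Substitute $t\in I_1$ for $x$ and calculate modulo $K\ot[I_1,F]$. We find that $N$ contains $tf(w)v$ for all values $f(w)$ of $f$ and all $v\in F^+$. These elements span a nonzero T-ideal. As before, it contains a nonzero T-ideal $B$ of $F$ generated by one multilinear polynomial. Take $B'=F$.

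In both cases $B$ is spanned by the values at words of finitely many multilinear polynomials, say of degree at most $e$. Such a value arises from an element of $B$ of degree at most $e$ by replacing some new, linearly occurring variables by words of length at least $2$. These replacements are derivations. Up to $\Inc$, the element of degree at most $e$ involves only $x_1,\dots,x_e$. So $B$ is finitely generated.
\end{proof}

\begin{theorem}\label{thm:free}
Let $K\supseteq\Qb$ be a field and let $N\subseteq K\ot F$ be admissible. There are a finitely generated $\Qb$-subalgebra $\Lambda\subseteq K$ and a finitely generated admissible submodule $L\subseteq\Lambda\ot F$ such that $KL=N$ and $(\Lambda\ot F)/L$ is projective over $\Lambda$.
\end{theorem}

\begin{proof}
We may assume $N\ne0$. Take $B$ and $B'$ from Lemma~\ref{lem:sand}. By Proposition~\ref{pp:adm}, for every noetherian $\Qb$-algebra $\Lambda'$, each admissible submodule between $\Lambda'\ot B$ and $\Lambda'\ot B'$ is finitely generated. We use this three times.

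First, $N$ is finitely generated. Let $\Lambda_0$ be generated by the coefficients of its generators, and let $K_0$ be its fraction field. Second, $L:=N\cap(\Lambda_0\ot F)$ is finitely generated, and $KL=N$. Put $Q=(\Lambda_0\ot F)/L$. Each multihomogeneous component $Q_\alpha$ is a finitely generated $\Lambda_0$-module. It suffices to find one $c\ne0$ such that all $Q_\alpha[1/c]$ are projective.

Suppose there is none. List the nonzero elements of the countable ring $\Lambda_0$ as $c_1,c_2,\dots$, with $\Lambda_0[1/c_1]$ regular. For each $j$, choose a maximal ideal $\fm_j\not\ni c_1\cdots c_j$ at which some $Q_\alpha$ is not free. Let $v_j$ be the valuation of $K_0$ given by the order of vanishing at $\fm_j$. Extend it to $K_1=K_0(t)$ by $v_j(\sum a_it^i)=\min v_j(a_i)$. Every nonzero element of $K_1$ has $v_j=0$ for almost all $j$. Put
$$\Lambda_1:=\{f\in K_1\mid v_j(f)\ge0\text{ for all }j\}\supseteq\Lambda_0[t].$$
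For $f,g\in\Lambda_1$ and large $e$, we have $v_j(f+t^eg)=\min(v_j(f),v_j(g))$ for all $j$. So a nonzero ideal of $\Lambda_1$ is generated by any of its elements that minimizes $\sum_jv_j$. Thus $\Lambda_1$ is a principal ideal domain.

Third, $L_1:=K_1L\cap(\Lambda_1\ot F)$ is finitely generated. Hence $cL_1\subseteq\Lambda_1L$ for some nonzero $c\in\Lambda_1$. Choose $j$ with $v_j(c)=0$, and let $\fo$ be the valuation ring of $v_j$ in $K_1$. Each component of $L_1$ is saturated, and so it is a direct summand. Therefore $\fo L=\fo L_1$ is a direct summand of $\fo\ot F$, and all $\fo\ot_{\Lambda_0}Q_\alpha$ are free.

The residue field of $\fo$ is an extension of $\Lambda_0/\fm_j$. So $\dim Q_\alpha/\fm_jQ_\alpha$ equals the generic rank of $Q_\alpha$. Thus every $Q_\alpha$ is free at $\fm_j$, a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}
Extension of scalars preserves strict inclusions. In characteristic zero it also preserves radical ideals, and it preserves T-ideals because $\theta s$ is polynomial in the coefficients of $\theta$. So we may assume $\bfk\supseteq\Qb$. Write $\cS=\cS_m$. A T-ideal is stable under the derivations of $F$, as one sees from the coefficient of $t$ in a substitution $x_l\mapsto x_l+tw$.

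\subsection{Prime T-ideals}
We first show that a prime T-ideal is finitely generated on a dense open set.

\begin{prop}\label{pp:prime}
Let $\fp$ be a prime T-ideal of $\cS$. There are a finitely generated T-ideal $\fa\subseteq\fp$ and an element $c\notin\fp$ such that $\fa[1/c]=\fp[1/c]$.
\end{prop}

\begin{proof}
{\bf Step 1. Symbols.} Give $y_i(w)$ the {\bf weight} $\gamma=(\alpha,i)$, where $\alpha$ is the multidegree of $w$. Order weights by $\alpha$, and then by $i$. This is a well-order. Let $\cS_{\le\gamma}$ and $\cS_{<\gamma}$ be generated by the variables of weight $\le\gamma$ and $<\gamma$. For $s\in\cS_{\le\gamma}$ with $\alpha\neq 0$, define its {\bf symbol}
$$\sigma_\gamma(s):=\sum_{w}\frac{\partial s}{\partial y_i(w)}\ot w\ \in\ \cS_{\le\gamma}\ot F_\alpha ,$$
the sum being over the words of multidegree $\alpha$. We extend $y_i$ and the derivations of $F$ to $\cS\ot F$ linearly over $\cS$.

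Call $\delta=w\,\partial/\partial x_l$ {\bf raising} if $|w|\ge2$, or if $w=x_{l'}$ with $l'>l$. It translates weights upward and preserves their order. Suppose that it takes $\gamma$ to a weight $\gamma'$. Since $\cS_{\le\gamma}\subseteq\cS_{<\gamma'}$, the chain rule gives $\delta s\in\cS_{\le\gamma'}$ and
\begin{equation}\label{eq:sym}
\delta s-y_i\big(\delta\,\sigma_\gamma(s)\big)\in\cS_{<\gamma'},\qquad \sigma_{\gamma'}(\delta s)=\delta\,\sigma_\gamma(s).
\end{equation}
If the translate of $\alpha$ has a negative entry, then $\delta$ kills $F_\alpha$ and we ignore it. By iteration, Eq.~(\ref{eq:sym}) also holds for nonempty products of raising derivations.

Let $K$ be the fraction field of $\cS/\fp$. Let $N_\gamma\subseteq K\ot F_\alpha$ be spanned by the symbols of the elements of $\fp\cap\cS_{\le\gamma}$, and let $q_\gamma$ be its codimension. Write $K_{\le\gamma}$ and $K_{<\gamma}$ for the subfields of $K$ generated by the images of $\cS_{\le\gamma}$ and $\cS_{<\gamma}$. The symbols are the relations of the module of K\"ahler differentials of $K_{\le\gamma}/K_{<\gamma}$. In characteristic zero this gives
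\begin{equation}\label{eq:trdeg}
q_\gamma=\operatorname{trdeg}(K_{\le\gamma}/K_{<\gamma}).
\end{equation}

By Eq.~(\ref{eq:sym}), $N^{(i)}:=\bigoplus_{\alpha\neq0}N_{(\alpha,i)}$ is stable under raising derivations. An element of $\Inc$ acts on a multihomogeneous element as a rational multiple of a product of raising derivations: move the variables one at a time, starting with the last. So $N^{(i)}$ is admissible. Theorem~\ref{thm:free} provides $\Lambda\subseteq K$ and modules $L^{(i)}$, and we may use one $\Lambda$ for all $i$. Write $L_\gamma$ for the component of $L^{(i)}$ of multidegree $\alpha$.

\smallskip\noindent
{\bf Step 2. Elimination.} Choose finitely many multihomogeneous generators of the $L^{(i)}$. Each is a $K$-linear combination of symbols of elements of $\fp$, and only finitely many such elements $s$ are needed. Choose a finite set $\Gamma$ of weights, with polynomial ring $\cS_\Gamma$, and an element $c\in\cS_\Gamma\setminus\fp$ such that
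\begin{enumerate}
\item $\Gamma$ contains the weights $(0,i)$ and the weights of the generators, and $\cS_\Gamma$ contains the chosen elements $s$;
\item the ring $R:=(\cS_\Gamma/(\fp\cap\cS_\Gamma))[1/c]\subseteq K$ contains $\Lambda$ and the coefficients of the linear combinations above.
\end{enumerate}
Let $\fa$ be the T-ideal generated by $\fp\cap\cS_\Gamma$. It is finitely generated, since $\cS_\Gamma$ is noetherian, and $(\cS/\fa)[1/c]$ is an $R$-algebra.

For $\gamma\notin\Gamma$, choose a decomposition $R\ot F_\alpha=RL_\gamma\oplus Q_\gamma$. Here $Q_\gamma$ is projective of rank $q_\gamma$. For a set $\Delta$ of weights outside $\Gamma$, put $\cB_\Delta:=\Sym_R(\bigoplus_{\gamma\in\Delta}Q_\gamma)$, and write $\cB$ when $\Delta$ consists of all of them. The maps $y_i$ define a homomorphism
$$\cB\longrightarrow(\cS/\fa)[1/c].$$
Call a finite set $\Delta$ {\bf closed} if the image of $\cB_\Delta$ contains all variables with weights in $\Delta$. Finite unions of closed sets are closed.

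We show by induction that every $\gamma\notin\Gamma$ lies in a closed set. The module $RL_\gamma$ is contained in the $R$-span of elements $u\,\sigma(s)$ of weight $\gamma$, where $s$ is one of the chosen elements and $u$ is a product of raising derivations. The product is nonempty because $\gamma\notin\Gamma$. Since $us\in\fa$, Eq.~(\ref{eq:sym}) expresses $y_i(u\,\sigma(s))$ modulo $\fa$ by variables of smaller weight. So, over $R$, the variables of weight $\gamma$ are expressed by $y_i(Q_\gamma)$ and finitely many variables of smaller weight. This completes the induction. In particular, the homomorphism above is surjective.

\smallskip\noindent
{\bf Step 3. The remaining relations.} Let $\fq$ be the kernel of $\cB\to K$, and put $\fq_\Delta=\fq\cap\cB_\Delta$. For closed $\Delta$, the ring $\cB_\Delta$ is a finitely generated domain over $\bfk$ of dimension $\dim R+\sum_{\gamma\in\Delta}q_\gamma$. Its image in $K$ contains the variables with weights in $\Delta$. By Eq.~(\ref{eq:trdeg}), this image has transcendence degree at least $\sum_{\gamma\in\Delta}q_\gamma$. So the prime $\fq_\Delta$ has height at most $\dim R$.

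Choose a closed $\Delta$ for which this height is largest. For a closed set $\Delta'\supseteq\Delta$, the ideal $\fq_\Delta\cB_{\Delta'}$ is a prime of the same height contained in $\fq_{\Delta'}$, and hence equal to it. Thus $\fq=\fq_\Delta\cB$ is a finitely generated ideal. So is its image $(\fp/\fa)[1/c]$. Adding finitely many elements of $\fp$ to $\fa$ now gives the proposition.
\end{proof}

\subsection{Radical T-ideals}
The rest is Raudenbush's argument~\cite{Ka}. Write $\{\Sigma\}$ for the smallest radical T-ideal containing $\Sigma$, which is the radical of the T-ideal generated by $\Sigma$.

Let $\fr$ be a radical T-ideal, let $ab\in\fr$, and let $\theta$ be an endomorphism. Put $\theta_t(x)=(1-t)x+t\theta(x)$ for $x\in X$. Then $\theta_t(a)\theta_t(b)=0$ in $(\cS/\fr)[t]$. Since $\cS/\fr$ is reduced, every coefficient of $\theta_t(a)$ annihilates every coefficient of $\theta_t(b)$. So $a\,\theta(b)\in\fr$. Thus $(\fr:a)$ is a radical T-ideal, and applying this twice gives
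\begin{equation}\label{eq:prod}
\{\Sigma\}\{\Sigma'\}\subseteq\{\Sigma\Sigma'\}.
\end{equation}

Suppose that ACC fails. By Zorn's lemma, there is a radical T-ideal $\fp$ which is maximal among those not of the form $\{\Sigma\}$ with $\Sigma$ finite. For each $a\notin\fp$, we then have $\{\fp,a\}=\{\Sigma,a\}$ for all sufficiently large finite sets $\Sigma\subseteq\fp$.

If $ab\in\fp$ with $a,b\notin\fp$, then Eq.~(\ref{eq:prod}) gives $\fp^2\subseteq\{\Sigma,a\}\{\Sigma,b\}\subseteq\{\Sigma,ab\}$. So $\fp=\{\Sigma,ab\}$, which is impossible. Hence $\fp$ is prime.

By Proposition~\ref{pp:prime}, there are $c\notin\fp$ and a finite set $\Sigma\subseteq\fp$ with $c\fp\subseteq\{\Sigma\}$. Enlarge $\Sigma$ so that $\{\fp,c\}=\{\Sigma,c\}$. Then
$$\fp^2\subseteq\fp\,\{\Sigma,c\}\subseteq\{\Sigma,c\fp\}=\{\Sigma\}.$$
So $\fp=\{\Sigma\}$, a contradiction. This completes the proof of Theorem~\ref{thm:main}.

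\end{document}
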